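\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caD}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}

\title{The Hilbert function of many general fat points in $\PP^1\times\PP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the bi-graded Hilbert function of $s$ general points of multiplicity $m$ in $\PP^1\times\PP^1$, for every $m$ and in every bi-degree, as soon as $s$ exceeds an absolute constant. Along the way we prove the SHGH Conjecture for points of equal multiplicity in $\PP^2$, for all but finitely many numbers of points. The proof degenerates the linear system along a curve with many nodes, each smoothed at its own speed, and then collides the fat points with the nodes so that all rounding errors cancel.
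\end{abstract}

\maketitle

\section{Introduction}

A point of multiplicity $m$ imposes $\binom{m+1}{2}$ linear conditions on the curves of a linear system. For general points of the plane, the {\it SHGH Conjecture} of Segre, Harbourne, Gimigliano and Hirschowitz predicts exactly when these conditions fail to have maximal rank. For $s$ points of the same multiplicity $m$, it is known when $s\le9$ \cite{Na60}, when $s$ is a square \cite{CM06,Ev07,Ro14}, when $m\le42$ \cite{Du07}, and when $s\ge4m^2$ \cite{Ro14}. The last result is an effective form of the asymptotic theorem of J.~Alexander and A.~Hirschowitz \cite{AH00}. With one further point of arbitrary multiplicity, the conjecture is known for $m\le10$; see \cite{Du08}.

In $\PP^1\times\PP^1$, double points were treated by M.V.~Catalisano, A.V.~Geramita and A.~Gimigliano \cite{CGG05}. E.~Carlini, M.V.~Catalisano and A.~Oneto \cite{CCO} computed the Hilbert function in the bi-degrees $(a,b)$ with $\min\{a,b\}\le m$, and in all bi-degrees for $m=3$. Following work of A.~Laface \cite{La02}, M.~Dumnicki \cite{Du10} settled the case $m\le8$ on all Hirzebruch surfaces.

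In 2026, OpenAI proved Nagata's conjecture and its qualitative analogue on every polarized surface \cite{OAIa,OAIb}; see also \cite{Te26,Br26,It26}. These theorems compute Seshadri constants. Thus they locate, to leading order in $m$, the degree in which curves begin to exist, but they do not give the Hilbert function near that degree.

Here we obtain the exact Hilbert function for all multiplicities at once, under a lower bound on $s$ which depends neither on the multiplicity nor on the bi-degree.

\subsubsection*{Formulation of the problem and main results.}
We work over $\CC$. Let $\XX=mP_1+\ldots+mP_s\subset\PP^1\times\PP^1$, where $m\geq 1$ and the $P_i$ are general, and let $I_\XX$ be its bi-homogeneous ideal. With $s$ understood, put
$$
D_m(a,b)=\dim(I_\XX)_{(a,b)},\qquad\text{so that}\qquad \HF_\XX(a,b)=(a+1)(b+1)-D_m(a,b).
$$
The function $D_m$ is symmetric. We set $D_0(a,b)=(a+1)(b+1)$ for $a,b\ge0$, and all the $D_m$ are zero when $a<0$. We write $z_+=\max\{z,0\}$, and $\binom n2=0$ for $n<2$.

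\begin{center}
\medskip
{\sc Question.} {\it What is $D_m(a,b)$ when $m$, $a$ and $b$ are arbitrary?}
\medskip
\end{center}

Our first result holds for any number of points.

\begin{theorem}\label{thm:linear}
There is an absolute constant $C$ such that, for all $m$ and $s$,
$$
\HF_\XX(a,b)=\min\left\{(a+1)(b+1),\ s\binom{m+1}{2}\right\}\qquad\text{whenever } a\ge Cm \text{ and } b\ge2m.
$$
\end{theorem}

The main result answers the question for all but finitely many values of $s$.

\begin{theorem}\label{thm:main}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$, $m\ge1$ and $a\ge b\ge0$, and put $\mu=(b-m)_+$.
\begin{enumerate}
\item If $b\ge2m$, then
$$D_m(a,b)=\left((a+1)(b+1)-s\binom{m+1}{2}\right)_+.$$
\item If $b<2m$ and $s$ is odd, then, with $d=a+b-m-\frac{s-1}{2}(2m-b)$,
$$D_m(a,b)=\left(\binom{d+2}{2}-\binom{d-b+1}{2}-s\binom{\mu+1}{2}\right)_+.$$
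\item If $b<2m$ and $s$ is even, then
$$D_m(a,b)=D_\mu\left(a-\tfrac s2(2m-b),\ b\right).$$
\end{enumerate}
\end{theorem}

In (3) we have $\mu<m$, so the recursion terminates and the theorem determines the whole Hilbert function. Part (2) rests on the following result in the plane. Its case $m_0=0$ is the SHGH Conjecture for $s\ge s_0$ points of equal multiplicity.

\begin{theorem}\label{thm:plane}
Let $s\ge s_0$, $m\ge1$ and $d\ge0$, and assume that $m_0=0$ or $0\le m_0\le d-2m$. The forms of degree $d$ on $\PP^2$ with multiplicity at least $m_0$ at one general point, and at least $m$ at $s$ further general points, form a space of dimension
$$
\left(\binom{d+2}{2}-\binom{m_0+1}{2}-s\binom{m+1}{2}\right)_+.
$$
\end{theorem}

\begin{remark}
The SHGH Conjecture predicts that one can take $s_0=9$, while the cases $s\le8$ reduce to at most nine points of the plane. We do not reach this value. Our constants are effective but very large, and the theorems above do not settle the range $9\le s<s_0$.
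\end{remark}

\begin{remark}
Passing to the normal bundle of a curve, and then letting the curve become nodal so as to shear the system by a freely chosen amount, is the idea of \cite{OAIa}. J.~Bruce \cite{Br26} recast it in terms of semistable models. Lemma~\ref{lem:moves}(3) is a form of the computation with triangles in those papers. Lemma~\ref{lem:cut} is the degeneration of C.~Ciliberto and R.~Miranda \cite{CM98}, and collisions of monomial schemes go back to A.~Hirschowitz \cite{Hi85}. The new ingredients are the use of many nodes with independent weights (Proposition~\ref{prop:sheets}) and the cancellation of errors in Lemma~\ref{lem:moves}(4) and Lemma~\ref{lem:steps}. We do not use the theorems of \cite{OAIa,OAIb}.
\end{remark}

\subsubsection*{Structure of the paper.}
Section~\ref{sec:tools} collects the tools. Section~\ref{sec:low} treats the range $2m\le b\le6m$, which is the main step. Section~\ref{sec:all} deduces the three theorems from it.

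\section{Approach and tools}\label{sec:tools}

\subsection{Plane curves and polygons}
Let $\caL_d(m_1,\ldots,m_r)$ be the vector space of forms of degree $d$ with multiplicities at least $m_i$ at general points of $\PP^2$. Negative multiplicities impose no condition, and exponents denote repetition. We use three known results. The first is the multiprojective-affine-projective method \cite[Theorem~1.5]{CGG05}:
\begin{equation}\label{eq:map}
D_m(a,b)=\dim\caL_{a+b}(a,b,m^s).
\end{equation}
The second is invariance under quadratic transformations \cite{Na60}: if $k=d-m_1-m_2-m_3$, then
\begin{equation}\label{eq:cremona}
\dim\caL_d(m_1,\ldots,m_r)=\dim\caL_{d+k}(m_1+k,m_2+k,m_3+k,m_4,\ldots,m_r).
\end{equation}
The third concerns a square number of points \cite{CM06,Ev07,Ro14}: for $n\ge4$ and all $d,m\ge0$,
\begin{equation}\label{eq:square}
\dim\caL_d(m^{n^2})=\left(\binom{d+2}{2}-n^2\binom{m+1}{2}\right)_+.
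\end{equation}

\begin{notation}
Throughout, $T=\binom{m+1}{2}$. For a finite-dimensional space $V\subset\CC[x,y]$, let $V[s]$ be the subspace of polynomials with multiplicity at least $m$ at $s$ general points. We always have $\dim V[s]\ge(\dim V-sT)_+$. We call $V$ {\it non-defective for $s$} if equality holds, and {\it non-defective} if it holds for every $s$.

For $0\le u\le b$ and $a\ge b-u$, put
$$
V(a,b,u)=\langle x^iy^j:\ 0\le j\le b,\ \ 0\le i\le a-(j-u)_+\rangle .
$$
The monomials with a given $j$ span the $j$-th {\it row}, whose {\it degree} is $a-(j-u)_+$. The smallest degree of a row, namely $a-b+u$, is the {\it width}.
\end{notation}

Thus $V(a,b,b)$ is the space of polynomials of bi-degree at most $(a,b)$. In general, $V(a,b,u)$ is the space of forms of degree $a+u$ with multiplicities at least $u$ and $a-b+u$ at the points at infinity of the $x$-axis and the $y$-axis.

\begin{remark}\label{rem:extremal}
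Independence of the conditions is preserved by removing points, and emptiness by adding points. So $V$ is non-defective once it is non-defective for those $s$ with $|\dim V-sT|<T$. For $m=1$ every $V$ is non-defective.
\end{remark}

\subsection{Lemmata}

\begin{lemma}\label{lem:translate}
Let $U,U'$ be subspaces of the space of polynomials of degree at most $n$ in a variable $z$.
\begin{enumerate}
\item As $\theta\to\infty$, the image of $U$ under $z\mapsto z+\theta$ tends to $\langle1,z,\ldots,z^{\dim U-1}\rangle$.
\item For general $\gamma\in\mathrm{GL}_2$, acting on binary forms of degree $n$, we have $\dim(\gamma U\cap U')=(\dim U+\dim U'-n-1)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a basis of $U$ with degrees $d_1<\ldots<d_q$. The Pl\"ucker coordinate of the translate indexed by $i_1<\ldots<i_q$ has degree at most $\sum d_l-\sum i_l$ in $\theta$. For the indices $0,\ldots,q-1$ it is a nonzero multiple of the Wronskian, which attains this degree. This proves (1). By (1) and symmetry, the orbit closure of $U$ contains the span of the lowest monomials, and that of $U'$ contains the span of the highest ones. These two spans are transversal, which gives (2).
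\end{proof}

\begin{lemma}\label{lem:cut}
Let $R$ be a row of $V=V(a,b,u)$. Let $A$ and $B$ be the sums of the rows on the two sides of $R$, with $R$ included in both, and let $A^\circ$ and $B^\circ$ be the same sums without $R$. Assume that:
\begin{enumerate}
\item the degrees of the rows of $A$ form an arithmetic progression;
\item for some $s'$ with $\dim A^\circ\le s'T\le\dim A$, both $A$ and $A^\circ$ are non-defective for $s'$;
\item $B$ and $B^\circ$ are non-defective.
\end{enumerate}
Then $V$ is non-defective.
\end{lemma}

\begin{proof}
If $s\le s'$, the points already impose independent conditions on $A\subset V$. So let $s=s'+s''$ with $s''>0$, and let $R$ be the $k$-th row. Write the elements of $V$ as $F=\sum_jt^{|j-k|}f_j(x)y^j$. As $t\to0$,
$$
t^kF(x,y/t)\to\sum_{j\ge k}f_jy^j,\qquad t^{-k}F(x,ty)\to\sum_{j\le k}f_jy^j.
$$
Rescale the $y$-coordinates of the two groups of points accordingly. By semicontinuity, $\dim V[s]$ is at most the dimension of the space of pairs in $A[s']\times B[s'']$ having the same component in $R$.

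Let $U,U'\subset R$ be the images of $A[s']$ and $B[s'']$. Since $A^\circ[s']=0$, we have $U\cong A[s']$, of dimension $\dim A-s'T$. By (1), the M\"obius transformations of $x$ lift to birational maps preserving $A$, and they act on $R$ in the standard way. After moving the first $s'$ points by such a map, Lemma~\ref{lem:translate}(2) gives
$$
\dim V[s]\le\dim B^\circ[s'']+(\dim U+\dim U'-\dim R)_+.
$$
If $B^\circ[s'']\ne0$, then the $s''$ points impose independent conditions on $B^\circ$. Hence $U'=R$, and the bound equals $\dim V-sT$. If $B^\circ[s'']=0$, then $\dim U'=(\dim B-s''T)_+$, and the bound is at most $(\dim V-sT)_+$.
\end{proof}

\subsection{Collisions}\label{sec:collisions}
Fix $N\ge2$, and let $E=\bigoplus_{j=0}^{N-1}\CC[x]w^j$.

\begin{definition}
A {\it profile} is a sequence $e=(e_0,\ldots,e_{N-1})\in\NN^N$. An element $\sum f_j(x)(w-w_0)^j$ of $E$ {\it satisfies $e$ at $(x_0,w_0)$} if $(x-x_0)^{e_j}$ divides $f_j$ for all $j$. A profile is {\it admissible} if it is non-decreasing, or if $e_j=(v-j)_+$ for some $v\le N$. In the latter case the condition is that of a point of multiplicity $v$.

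Let $\caD$ be a finite family of admissible profiles, and let $|\caD|$ be the sum of all their entries. Imposing them at points with distinct $x$-coordinates defines an irreducible family of submodules of $E$ of colength $|\caD|$. Let $Y(\caD)$ be its closure in the Quot scheme. We say that $\caD$ {\it reaches} a profile $e$ if $M_e=\bigoplus_jx^{e_j}\CC[x]w^j$ belongs to $Y(\caD)$.

The {\it spread} of a sequence is its maximum minus its minimum. A profile $e$ has {\it type} $(\sigma,K)$ if the sequence $(e_j+\sigma j)_j$ has spread at most $K$; we call the real number $\sigma$ the {\it slope}. We write $\caD\leadsto(\sigma,K)$ if $\caD$ reaches a profile of this type.
\end{definition}

Denote by $f^\uparrow$ the non-decreasing rearrangement of a sequence $f$. For an integer $k\ge0$, define $S_ke$ by
$$
(S_ke)_j=f^\uparrow_j-kj,\qquad\text{where } f_j=e_j+kj.
$$
We write $\caD+\caD'$ for the disjoint union of two families. A single admissible profile reaches itself.

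\begin{lemma}\label{lem:reach}
Suppose that $\caD$ reaches $e$ and $\caD'$ reaches $e'$.
\begin{enumerate}
\item $\caD+\caD'$ reaches $e+e'$.
\item $\caD$ reaches $S_ke$ for every integer $k\ge0$.
\item Let $\alpha,\tau$ be integers, and suppose that $e$ has type $(\tau,1)$. The elements $\sum f_jw^j\in E$ with $\deg f_j\le\alpha-\tau j$ which satisfy $\caD$ at general points form a space of dimension at most $\chi_+$, where
$$\chi=\sum_{j=0}^{N-1}(\alpha-\tau j+1)-|\caD|.$$
\end{enumerate}
\end{lemma}

We call $\chi$ the {\it virtual dimension} of the space in (3).

\begin{proof}
(1) The sets $Y(\caD)$ are invariant under translations of $x$, and intersection is a morphism on pairs of submodules whose quotients have disjoint supports. Hence $\bigoplus x^{e_j}(x-\theta)^{e'_j}\CC[x]w^j$ lies in $Y(\caD+\caD')$ for $\theta\ne0$. Let $\theta\to0$.

(2) The automorphism $w\mapsto w+\theta x^k$ of $E$ sends fat points to fat points, and it preserves every condition with non-decreasing profile. So it preserves $Y(\caD)$. It also respects the grading $\deg x=1$, $\deg w=k$. The part of $M_e$ of degree $D$ is $x^D\langle z^j:e_j+kj\le D\rangle$, where $z=w/x^k$, and the automorphism acts by $z\mapsto z+\theta$. By Lemma~\ref{lem:translate}(1), applied in each degree, the limit as $\theta\to\infty$ is $M_{S_ke}$.

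(3) For $M_e$ the dimension is $\sum_j(\alpha+1-\tau j-e_j)_+$. The integers in parentheses differ by at most $1$, so no two of them have opposite signs, and the sum is $\chi_+$. Now use semicontinuity.
\end{proof}

\begin{lemma}\label{lem:moves}
Suppose that $\caD\leadsto(\sigma,K)$ and $\caD'\leadsto(\sigma',K')$.
\begin{enumerate}
\item {\rm(Addition)} $\caD+\caD'\leadsto(\sigma+\sigma',K+K')$.
\item {\rm(Reflection)} $\caD\leadsto(2k-\sigma,K)$ for every integer $k$ with $0\le k\le\sigma$.
\item {\rm(Straightening)} Let $1\le v\le N$ and $\rho=v/N$. Consider $r\geq 1$ points of multiplicity $v$, together with one non-decreasing profile of type $(-\varphi,1)$, where $r\rho-\varphi\in\NN$. This family reaches a profile of type
$$\big(r\rho^2-\varphi,\ r\rho(1-\rho)+1\big).$$
\item {\rm(Folding)} Let $q=\lceil K'/(N-1)\rceil$. If $\sigma\ge0$ and $\sigma'\ge q$ are integers, then
$$\caD+\caD'\leadsto\big(\sigma+\sigma'-2q,\ \max\{K,K'\}\big).$$
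\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:reach}(1). For the rest, note that rearrangement preserves entrywise inequalities. Hence, if $f-f'$ has spread at most $K$, then so does $f^\uparrow-f'^\uparrow$.

(2) Apply $S_k$. The sequence $e_j+kj$ differs from $(k-\sigma)j$ by a sequence of spread at most $K$, and the rearrangement of $(k-\sigma)j$ is $(\sigma-k)j$ plus a constant.

(3) Let $e$ be the sum of the profiles, and put $k=r\rho-\varphi$ and $\delta=r\rho(1-\rho)$. Up to a sequence of spread at most $1$, we have $e_j+kj=f(j)$, where
$$f(z)=r(v-z)_++r\rho z,\qquad 0\le z\le N.$$
We claim that
\begin{equation}\label{eq:V}
\delta j\le f^\uparrow_j-r\rho v\le\delta(j+1).
\end{equation}
If $\rho=1$, then $f$ is constant and this is clear. Otherwise $f$ is linear on $[0,v]$ and on $[v,N]$, with $f(0)=f(N)=rv$ and $f(v)=r\rho v$. So for $0\le l\le N$ the set $\{f\le r\rho v+\delta l\}$ is an interval of length $l$. Choose $l$ with $f_j^\uparrow=r\rho v+\delta l$. The interval contains at least $j+1$ integers, and its interior contains at most $j$. Hence $j\le l\le j+1$, which is \eqref{eq:V}. It follows that $S_ke$ has type $(k-\delta,\delta+1)$, and $k-\delta=r\rho^2-\varphi$.

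(4) After applying $S_\sigma$ and $S_{\sigma'}$, we may assume that $z_j=e_j+\sigma j$ and $z'_j=e'_j+\sigma'j$ are non-decreasing. The sequence $f_j=z'_j-qj$ satisfies $f_{j+1}\ge f_j-q$ and $f_0\ge f_{N-1}$. Its set of values therefore has no gap longer than $q$. Indeed, $f$ could cross such a gap only upwards, and this would force $f_0<f_{N-1}$. Thus $f_j^\uparrow-qj$ is non-increasing.

Put $e''=S_{\sigma'-q}e'$. Then $e''_j+(\sigma'-2q)j=f^\uparrow_j-qj$, and this sequence has spread at most $K'$, as in (2). The sum of a non-decreasing and a non-increasing sequence has spread at most the larger of their spreads. So $e+e''$ has the required type.
\end{proof}

Folding keeps the spreads from adding up. To decrease them we use the following profiles. A {\it step} is a non-decreasing profile $e$ such that, for some $\iota\in\{0,1\}$, the sequence $e_j-\iota j$ is monotone and takes exactly two values, which are consecutive and occur at least $N/3$ times each.

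\begin{lemma}\label{lem:steps}
Let $\caD\leadsto(\sigma,K)$, where $K\ge1$ and $\sigma\ge3K(2K+1)$ are integers. Let $\caD'$ consist of $3K$ copies of a step. Then $\caD+\caD'\leadsto(\sigma',1)$ for an integer $\sigma'$ with
$$\sigma'\ge\sigma-3K(2K+1),\qquad \sigma'\equiv\sigma-3K\iota\pmod2.$$
\end{lemma}

\begin{proof}
Let $e$ be the current profile, $\sigma$ its slope, and $z_j=e_j+\sigma j$. The operation $S_\sigma$ puts $z$ in non-decreasing order. Then $z_j-Kj$ is non-increasing, so a further application of $S_{\sigma-K}$ reverses $z$, up to a constant, and lowers the slope by $2K$. We can therefore order $z$ oppositely to the step and then add the step. The slope drops by $\iota$ or by $2K+\iota$. Up to a constant, the effect on $z$ is to subtract $1$ from its $\kappa$ largest entries, where $\kappa$ is fixed and $N/3\le\kappa\le2N/3$.

A spread at most $1$ remains at most $1$. Suppose that the spread is at least $2$, and let $p$ and $p'$ be the numbers of maximal and minimal entries. There are three mutually exclusive cases.
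\begin{itemize}
\item If $p\le\kappa$ and $p'\le N-\kappa$, the spread decreases.
\item If $p>\kappa$, the spread and $p'$ are unchanged, and $p$ decreases by $\kappa$.
\item If $p'>N-\kappa$, the spread and $p$ are unchanged, and $p'$ decreases by $N-\kappa$.
\end{itemize}
Since $\kappa$ and $N-\kappa$ are at least $N/3$, the first case occurs within three operations. So $3K$ operations suffice.
\end{proof}

\section{Hilbert function in low bi-degrees}\label{sec:low}

\subsection{Degeneration to two sheets}\label{sec:sheets}
Let $\varepsilon\in\{0,1\}$, $b\ge4$ and $a\ge\varepsilon b$, and put
$$
V=\langle x^iy^j:\ 0\le j\le b,\ \ 0\le i\le a-\varepsilon j\rangle,\qquad h=\lfloor b/2\rfloor.
$$
Fix an irrational number $c$ with $h<c<h+1$. A {\it weight} is a rational number $\varphi\in(0,1]$. For $0\le j\le h$ we set
$$p_j(\varphi)=\lfloor\varphi(c-j)\rfloor.$$
Take $n\ge1$ distinct numbers $x_1,\ldots,x_n$, called {\it nodes}, with weights $\varphi_1,\ldots,\varphi_n$. We attach to them two spaces $W_1$ and $W_2$, called {\it sheets}. The sheet $W_\nu$ consists of the polynomials $\sum_{j<N_\nu}f_j(x)w^j$ with $\deg f_j\le\alpha_\nu-\tau_\nu j$ which satisfy a prescribed profile at each $(x_i,0)$. The data are as follows.
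$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c}
\nu&N_\nu&\alpha_\nu&\tau_\nu&\text{profile of a node of weight }\varphi&\text{its type}\\ \hline
1&h+1&a+nh&n+\varepsilon&h-p_j(\varphi)&(-\varphi,1)\\
2&b-h&a+(n-\varepsilon)b&2n-\varepsilon&p_j(\varphi)+j+1&(\varphi-1,1)
\end{array}
$$
Both profiles are non-decreasing, because $0<\varphi\le1$.

\begin{proposition}\label{prop:sheets}
The virtual dimensions of $W_1$ and $W_2$ add up to $\dim V$. Moreover, divide any list of multiplicities into two lists. Let $V'\subset V$ be cut out by general fat points with all the multiplicities, and let $W_\nu'\subset W_\nu$ be cut out by general fat points with those of the $\nu$-th list. Then
$$\dim V'\le\dim W'_1+\dim W'_2.$$
\end{proposition}

\begin{proof}
Put $a_j=a-j(n+\varepsilon)$, $b_j=b-2j$ and $p_{ij}=p_j(\varphi_i)$. The $j$-th rows of the two sheets have virtual dimensions
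\begin{equation}\label{eq:rows}
a_j+1+\sum_ip_{ij}\qquad\text{and}\qquad a_j+(n-\varepsilon)b_j+1-n-\sum_ip_{ij}.
\end{equation}
Their sum is $v_j-v_{j+1}$, where $v_j=(b_j+1)(a_j+1-\varepsilon b_j/2)$. If $b$ is odd, then $v_{h+1}=0$. If $b$ is even, the row $j=h$ occurs only in $W_1$, and it contributes $a_h+1=v_h$. In both cases the total is $v_0=\dim V$.

\smallskip
\noindent{\it Step 1: the curve.}
Replace $c$ by a nearby rational number, so that the $p_{ij}$ are unchanged and no $\varphi_i(c-j)$ is an integer. Choose $\lambda$ such that $\lambda$, $\ell_i=\lambda/\varphi_i$ and $\Delta_j=\lambda(c-j)$ are positive integers for all $i$ and all $j\le h$. Thus $p_{ij}<\Delta_j/\ell_i<p_{ij}+1$.

Let $\beta=\prod(x-x_i)$ and
$$Q=y(y-\beta(x))+\gamma(x),\qquad\deg\gamma<n.$$
For $\gamma=0$, the function $Q$ has a non-degenerate critical point at each $(x_i,0)$. The map sending $\gamma$ to the $n$ nearby critical values has differential $\gamma\mapsto(\gamma(x_i))_i$, which is invertible. So we can choose $\gamma$, with coefficients in $t\CC[[t]]$, such that the critical values are $-t^{\ell_i}$. By the Morse lemma with parameters, the family $Q=0$ is given near $(x_i,0)$ by
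$$\xi\zeta=t^{\ell_i}$$
in suitable formal coordinates. We label them so that, for $t=0$, $\xi$ is a parameter on the branch $y=0$ and $\zeta$ is a parameter on the branch $y=\beta$.

As a polynomial in $y$, $Q$ has two roots $y_1\equiv0$ and $y_2\equiv\beta\pmod t$ in $\CC[x,\beta^{-1}][[t]]$. Since $y_1=(\gamma+y_1^2)/\beta$ and $y_2=\beta-y_1$, the coefficients of $y_1$ are rational functions of negative degree, and those of $y_2$ have degree at most $n$. For a polynomial $G(x,y)$ write $G^{(\nu)}=G(x,y_\nu)$.

\smallskip
\noindent{\it Step 2: the normal bundle.}
Ranks at general points are unchanged by field extension, so we may work over $\KK=\CC((t))$. Give $x,y$ the degrees $1,\varepsilon$. Let $V_j\subset\KK[x,y]$ consist of the polynomials with $y$-degree at most $b_j$ and weighted degree at most $a_j$. Then $V_0=V\otimes\KK$. Since $Q$ has $y$-degree $2$ and weighted degree $n+\varepsilon$, we have $V_j\cap(Q)=QV_{j+1}$. Put $U_j=V_j/QV_{j+1}$. Then $V_0$ has a basis of elements $Q^jG$, where $0\le j\le h$ and $G$ runs through lifts of a basis of $U_j$.

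If $x_0\in\CC$ is not a node, then $x$ and $Q$ are local coordinates at $(x_0,y_\nu(x_0))$. Substitute $Q=\theta w$, divide the basis element $Q^jG$ by $\theta^j$, and let $\theta\to0$. The limit is $G^{(\nu)}w^j$. By semicontinuity, $\dim V'\le\dim_\KK U'$, where $U'\subset\bigoplus U_j$ consists of the $(G_j)$ such that, for $\nu=1,2$, the function $\sum G_j^{(\nu)}w^j$ has the multiplicities of the $\nu$-th list at any chosen points away from the nodes. We choose points $(x_0,t^\lambda w_0)$ for the first list and $(x_0,w_0)$ for the second, each with general $(x_0,w_0)\in\CC^2$.

\smallskip
\noindent{\it Step 3: the limit $t\to0$.}
Let $M_j\subset U_j$ consist of the $G$ for which $t^{-\Delta_j}G^{(1)}$ and $G^{(2)}$ involve no negative powers of $t$. It is a free $\CC[[t]]$-module of rank $\dim_\KK U_j$. Setting $t=0$ in these two series embeds $M_j/tM_j$ into the space of pairs $(g_1,g_2)$ of elements of $\CC[x,\beta^{-1}]$. By Step~1,
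$$\deg g_1\le a_j,\qquad\deg g_2\le a_j+(n-\varepsilon)b_j.$$
At the $i$-th node, expand
$$G=\sum_{k\ge0}A_k(t)\xi^k+\sum_{k>0}B_k(t)\zeta^k.$$
We obtain $G^{(1)}$ by substituting $\zeta=t^{\ell_i}/\xi$, and $G^{(2)}$ by substituting $\xi=t^{\ell_i}/\zeta$. So for $G\in M_j$ we have
$$\operatorname{ord}_tA_k\ge\Delta_j,\qquad\operatorname{ord}_tB_k\ge\max\{0,\Delta_j-k\ell_i\}.$$
It follows that $\xi^{-k}$ can occur in $g_1$ only if $k\ell_i\le\Delta_j$, and that $\zeta^k$ can occur in $g_2$ only if $k\ell_i\ge\Delta_j$. Therefore, at $x_i$, the function $g_1$ has a pole of order at most $p_{ij}$, and $g_2$ has a zero of order at least $p_{ij}+1$. If $b$ is even and $j=h$, then $G$ does not involve $y$, so $G^{(2)}=G^{(1)}$ and $g_2=0$.

Finally,
$$t^{-\Delta_0}\sum_jG_j^{(1)}(t^\lambda w)^j=\sum_jt^{-\Delta_j}G_j^{(1)}w^j.$$
Hence the conditions defining $U'$ specialize to the conditions that $F_1=\sum g_{1,j}w^j$ and $F_2=\sum g_{2,j}w^j$ have the given multiplicities at the points $(x_0,w_0)$. The bounds above say that $\beta^hF_1(x,w)\in W_1$ and $F_2(x,\beta w)\in W_2$. These two changes preserve multiplicities away from the nodes, so $\dim_\KK U'\le\dim W_1'+\dim W_2'$.
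\end{proof}

The weights let us move dimensions from one sheet to the other, one at a time. Put $H=\binom{h+1}{2}$ and $|p(\varphi)|=\sum_{j=0}^hp_j(\varphi)$. We call two nodes {\it twins} if, for some real $\psi\in[0,1]$, both have type $(-\psi,1)$ on the first sheet and type $(\psi-1,1)$ on the second.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item We have $0\le|p(\varphi)|\le H$ for every weight. Every integer in $[0,2H]$ equals $|p(\varphi)|+|p(\varphi')|$ for the weights of some pair of twins.
\item A node of weight $1/(\lfloor h/2\rfloor+1)$ is a step on both sheets.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $\varphi$ increases through $(0,1]$, the number $|p(\varphi)|$ increases from $0$ to $H$. It jumps at the points $k/(c-j)$, which are distinct because $c$ is irrational. So every jump equals $1$. Take either two equal weights, or two weights close to a jump point $\psi$ and on opposite sides of it.

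(2) Here $p_j=1$ for $j<\lceil h/2\rceil$, and $p_j=0$ otherwise. Since $h\ge2$ and $N_\nu\in\{h,h+1\}$, we have $N_\nu/3\le\lceil h/2\rceil\le2N_\nu/3$.
\end{proof}

\subsection{The case $2m\le b\le6m$}

\begin{theorem}\label{thm:band}
There is an absolute constant $C$, which we take to be an integer at least $6$, such that $V(a,b,u)$ is non-defective whenever $2m\le b\le6m$ and its width is at least $Cm$.
\end{theorem}

\begin{proof}
We may assume $m\ge2$. The space $V(a,b,u)$ is cut out in $V(a+u,b,0)$ by a point of multiplicity $u$, and in $V(a,b,b)$ by a point of multiplicity $b-u$. In either case an automorphism of $\PP^2$, or of $\PP^1\times\PP^1$, preserves the larger space and moves that point to a general one. We use the description with the smaller multiplicity, which we call $v$; thus $v\le h$.

After renaming $a$, we have a space $V$ as in Section~\ref{sec:sheets}, with $a\ge Cm$, one {\it extra point} of multiplicity $v$, and $s$ points of multiplicity $m$. Put
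$$\chi=\dim V-\binom{v+1}{2}-sT.$$
By Remark~\ref{rem:extremal} we may assume $|\chi|<T$. We must show that the points cut out a subspace of dimension at most $\chi_+$.

We shall fix a large absolute constant $\Lambda$, then an integer $K\geq 1$ depending only on $\Lambda$, and finally $C$, so large that
$$g:=\lfloor a/(\Lambda h)\rfloor\ge3K(2K+1).$$
This is possible because $m\le h\le3m$. The constants implied by $O(\cdot)$ below are absolute; in particular they do not depend on $\Lambda$, $K$ or $C$.

Take $n=23g+3K\le24g$ general nodes. Of these, $3K$ are the steps of Lemma~\ref{lem:weights}(2). The others are divided into $g$ {\it blocks}, each made of seven {\it ordinary} nodes and eight pairs of twins.

\smallskip
\noindent{\it Step 1: distributing the points.}
Put the extra point and $s_1$ of the other points on the first sheet, and the remaining $s_2=s-s_1$ points on the second. By \eqref{eq:rows}, the resulting virtual dimensions are
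$$
\chi_1=B+\sum_{i=1}^n|p(\varphi_i)|-s_1T,\qquad\chi_2=\chi-\chi_1,
$$
where $B=(h+1)(a+1)-(n+\varepsilon)H-\binom{v+1}{2}$. Since $T\le H$, we can choose $s_1$ with
$$8gH\le s_1T-B\le16gH.$$
The $7g+3K$ ordinary nodes and steps contribute between $0$ and $8gH$ to $\chi_1$. By Lemma~\ref{lem:weights}(1), the $8g$ pairs of twins can contribute any integer between $0$ and $16gH$. So, {\it whatever the weights of the ordinary nodes}, we can choose the twins so that
\begin{equation}\label{eq:balance}
\chi_1=0,\qquad\chi_2=\chi.
\end{equation}

We have $s_\nu T=N_\nu a+O(gh^2)$ for $\nu=1,2$. Also $T\le h^2\le18T$ and $\Lambda gh\le a\le2\Lambda gh$. Divide the $s_\nu$ points among the $g$ blocks as evenly as possible, and assign the extra point to one block. Each block then receives a number $r_\nu$ of points of multiplicity $m$ on the $\nu$-th sheet, with
$$r_\nu\ge\Lambda-O(1),\qquad r_\nu=O(\Lambda).$$
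Put $\rho_\nu=m/N_\nu$, so that $1/4\le\rho_\nu\le1$.

\smallskip
\noindent{\it Step 2: one block.}

\smallskip
\noindent{\it Claim. The ordinary weights of a block can be chosen so that the following holds for every choice of its twins. On the $\nu$-th sheet, the nodes and points of the block reach a profile of type}
$$\big(r_\nu\rho_\nu^2+O(1),\ \ r_\nu\rho_\nu(1-\rho_\nu)+O(1)\big),$$
{\it whose slope is an integer of any prescribed parity.}

\smallskip
\noindent{\it Proof of the Claim.}
Give the first two nodes weights congruent to $r_1\rho_1$ and to $-r_2\rho_2$ modulo $1$. Give the third node weight $v/N_1$ if the block contains the extra point and $v>0$, and weight $1$ otherwise. By Lemma~\ref{lem:moves}(3), the $\nu$-th node straightens the $r_\nu$ points on the $\nu$-th sheet, and the third node straightens the extra point if there is one. Now add up, on each sheet, the profiles obtained from the points and these three nodes. We get profiles of the stated form, with rational slopes $\sigma_1$ and $\sigma_2$.

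By a {\it flip} we mean the reflection of Lemma~\ref{lem:moves}(2) with $k=\lfloor\sigma\rfloor$. It lowers the slope $\sigma$ by less than $2$, and changes its sign modulo $2$. We shall perform a bounded number of flips and additions of nodes. For large $\Lambda$ the slopes stay positive, so the flips are allowed, and the types keep the stated form.

Give the fourth and fifth nodes the weights
$$\varphi'\equiv\frac{\sigma_1-\sigma_2}{2},\qquad\varphi''\equiv\frac{\sigma_1+\sigma_2}{2}\pmod1.$$
On the first sheet, add both nodes; the slope becomes $\sigma_1-\varphi'-\varphi''$, an integer. On the second sheet, add the fourth node, flip, and add the fifth. The slope becomes congruent to $-\sigma_2-\varphi'+\varphi''$ modulo $1$, so it is again an integer.

For each pair of twins, add one twin, flip, and add the other. This takes an integer slope to an integer of the same parity. Finally, give the sixth and seventh nodes weight $1/2$. On either sheet we may treat them as twins, which preserves the parity, or simply add both, which changes it. This proves the Claim.

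\smallskip
Choose the ordinary weights by the Claim, and then the twins so that \eqref{eq:balance} holds. The spreads in the Claim are $O(\Lambda)$, and we take for $K$ an integer bound for them.

\smallskip
\noindent{\it Step 3: all the blocks.}
Fix a sheet and drop the index $\nu$. We combine the blocks one at a time by Lemma~\ref{lem:moves}(4). The spread stays at most $K$. When a block is folded in, the loss of slope is
$$
2q\le\frac{2r\rho(1-\rho)}{N-1}+O(1)=r\rho^2\,\frac{2(N-m)}{m(N-1)}+O(1)\le\frac56\,r\rho^2+O(1).
$$
Indeed, the fraction is at most $2/3$ if $m\ge3$, while for $m=2$ it equals $(N-2)/(N-1)$ with $N\le7$. So each block raises the slope by at least
$$r\rho^2/6-O(1)\ge\Lambda/96-O(1).$$
We fix $\Lambda$ so that this is at least $50$; in particular the hypotheses of Lemma~\ref{lem:moves}(4) hold. Together, the blocks reach type $(\sigma,K)$, for an integer $\sigma\ge50g$ of any prescribed parity.

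Now add the $3K$ steps by Lemma~\ref{lem:steps}. We reach type $(\sigma',1)$, where
$$\sigma'\ge49g\ge2n\ge\tau.$$
Prescribe the parity so that $\sigma'\equiv\tau\pmod2$. The reflection with $k=(\sigma'+\tau)/2$ then gives type $(\tau,1)$.

By Lemma~\ref{lem:reach}(3), we get $\dim W_\nu'\le(\chi_\nu)_+$ on both sheets. By Proposition~\ref{prop:sheets} and \eqref{eq:balance}, we conclude that $\dim V'\le\chi_+$.
\end{proof}

\section{Arbitrary bi-degrees}\label{sec:all}

\subsection{The case $b\ge2m$}

\begin{proposition}\label{prop:wide}
If $b\ge2m$ and the width of $V(a,b,u)$ is at least $Cm$, then $V(a,b,u)$ is non-defective.
\end{proposition}

\begin{proof}
We use induction on $b$. By Theorem~\ref{thm:band} we may assume $b>6m$. Then $u\ge3m$ or $b-u\ge3m$. So, counting from the bottom or from the top, the first $3m+1$ rows have degrees in arithmetic progression. Let $d_k$ be the total dimension of the first $k$ rows from that end, and put $s'=\lceil d_{2m+1}/T\rceil$. Every row has dimension at least $m+1$, so $d_{3m+1}\ge d_{2m+1}+T$. Hence
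$$d_k\le s'T\le d_{k+1}\qquad\text{for some } k \text{ with } 2m+1\le k\le3m.$$
Cut along the $(k+1)$-th row, with $A$ the sum of the first $k+1$ rows. Up to a power of $y$, each of $A,A^\circ,B,B^\circ$ is a space $V(a',b',u')$ with $2m\le b'<b$ and width at least $Cm$. They are non-defective by induction, and Lemma~\ref{lem:cut} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $u=b$ in Proposition~\ref{prop:wide}.
\end{proof}

\subsection{Plane curves}

Put $C'=3C+7$.

\begin{proposition}\label{prop:plane}
If $d\ge C'm$ and $0\le m_0\le d-2m$, then $\caL_d(m_0,m^s)$ has the dimension stated in Theorem~\ref{thm:plane}, for every $s$.
\end{proposition}

\begin{proof}
If $m_0\ge Cm$, apply Proposition~\ref{prop:wide} to $V(d,d-m_0,0)$, whose width is $m_0$.

Suppose that $m_0<Cm$. We now describe $\caL_d(m_0)$ as $V(d-m_0,d,m_0)$. Let $n=C+2$, and let $e$ be the least non-negative integer with $\binom{e+2}{2}\ge n^2T$. Then $Cm\le e\le2nm$, and so $d-e-1\ge\max\{2m,m_0\}$.

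Cut along the row $j=d-e$, with $A$ the upper part. Up to powers of $y$, the spaces $A$ and $A^\circ$ consist of all polynomials of degree at most $e$ and $e-1$. By \eqref{eq:square} and the choice of $e$, they satisfy the hypotheses of Lemma~\ref{lem:cut} with $s'=n^2$. The spaces
$$B=V(d-m_0,d-e,m_0),\qquad B^\circ=V(d-m_0,d-e-1,m_0)$$
have widths $e$ and $e+1$, so they are non-defective by Proposition~\ref{prop:wide}. Lemma~\ref{lem:cut} completes the proof.
\end{proof}

We set $s_0=2(C'+1)^2$. If $s\ge s_0$, then $sT\ge(C'm+1)^2$ for every $m\geq 1$, and Theorem~\ref{thm:linear} gives
\begin{equation}\label{eq:empty}
D_m(C'm,C'm)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
For $d\ge C'm$ use Proposition~\ref{prop:plane}. For $d<C'm$, a polynomial of degree at most $d$ has bi-degree at most $(C'm,C'm)$, so the space is zero by \eqref{eq:empty}. The stated value is a lower bound for the dimension, so it is zero too.
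\end{proof}

\subsection{The complete bi-graded Hilbert function}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:linear} if $a\ge Cm$, and from \eqref{eq:empty} otherwise.

Let $b<2m$, and start from \eqref{eq:map}. Consider a system of degree $d$ with a point of multiplicity $d-b$. Apply \eqref{eq:cremona} to that point and to two points of multiplicity $m$. The degree and the first multiplicity drop by $2m-b$, and the other two multiplicities become $b-m$. The new system has the same form, so the operation can be repeated.

\smallskip
\noindent{\sc[Case $s$ even]} After $s/2$ operations we obtain $\caL_{a'+b}(a',b,\mu^s)$, where $a'=a-\frac s2(2m-b)$. If $a'<0$, this is zero, since the multiplicity $b$ exceeds the degree. Otherwise its dimension is $D_\mu(a',b)$, by \eqref{eq:map}. This proves (3).

\smallskip
\noindent{\sc[Case $s$ odd]} First apply \eqref{eq:cremona} to the multiplicities $a,b,m$, which gives
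$$\caL_{a+b-m}(a-m,b-m,m^{s-1}).$$
After $(s-1)/2$ operations we obtain $\caL_d((d-b)_+,\mu^s)$, with $d$ as in the statement. If $d<0$ or $\mu=0$, the formula is immediate. Otherwise, note that $b<2m$ gives $2\mu<b$. So $(d-b)_+$ is either zero or at most $d-2\mu$, and Theorem~\ref{thm:plane}, applied with multiplicity $\mu$, proves (2).
\end{proof}

\begin{example}
Let $s\ge s_0$ be odd, $a\geq b$ and $m<b<2m$. Quadratic transformations preserve the virtual dimension. So Theorem~\ref{thm:main}(2) shows that $D_m(a,b)$ exceeds its expected value exactly when
$$d\le b-2\qquad\text{and}\qquad\binom{d+2}{2}>s\binom{b-m+1}{2}.$$
For instance, take $a=(2m-1)(m-2)$, $b=m+1$ and $s=4m-7$, with $m$ large. Then $d=b-2$ and $D_m(a,b)=\frac{(m-3)(m-4)}{2}+1$. This is the family of defect one found in \cite[Appendix~B]{CCO}.
\end{example}

\end{document}
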